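\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\osc{\operatorname{osc}}

\begin{document}

\title[Radial NLW of arbitrary growth]{Global regularity for radial defocusing wave equations of arbitrary growth in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing wave equation $-\phi_{tt}+\Delta\phi=f(\phi)$ in two spatial dimensions. We show that all smooth radial initial data give rise to global smooth solutions, provided that $f$ is smooth and is comparable to a non-decreasing function for large values of its argument. There is no restriction on the size of the data or on the rate of growth of $f$; the published large data theory stops at the Moser--Trudinger growth $e^{C\phi^2}$. We also obtain global well-posedness for radial data in $H^s\times H^{s-1}$ for every $s>1$, and scattering for compactly supported radial data when $f$ is superconformal.
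\end{abstract}

\maketitle

\section{Introduction}

Let $f:\R\to\R$ be smooth, and consider solutions $\phi:\R\times\R^d\to\R$ to the nonlinear wave equation
\begin{equation}\label{nlw}
-\phi_{tt}+\Delta\phi=f(\phi)
\end{equation}
with initial data $\phi(0)=\phi_0$, $\phi_t(0)=\phi_1$. We call the equation \emph{defocusing} if $\xi f(\xi)\geq 0$ for all large $|\xi|$. In that case $f$ has a non-negative antiderivative $F$, and the energy density
\begin{equation}\label{density}
e:=\frac12\phi_t^2+\frac12|\nabla\phi|^2+F(\phi)
\end{equation}
is non-negative and obeys a conservation law. The global regularity problem, which goes back to J\"orgens \cite{jorgens} (see also \cite{strauss}, \cite{bourgain}), asks whether smooth data always lead to a global smooth solution.

For $d=1$ the answer is yes for every defocusing $f$, since the energy controls the supremum of $\phi$. For $d=3$ it is yes for odd powers up to the quintic \cite{jorgens}, \cite{struwe-5}, \cite{grillakis}, while supercritical defocusing systems can blow up \cite{tao-system}. For $d\geq4$ the answer is no: Shao, Wei and Zhang \cite{swz} recently constructed blowup for $f(\phi)=\phi^p$ with $p$ large and odd, from data that are radial when $d=4,5$. See also \cite{cip} for low powers in high dimensions.

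The case $d=2$ is the borderline one. Here the energy only just fails to control the supremum, and the Moser--Trudinger inequality gives access to nonlinearities that grow like $e^{C\phi^2}$. For such nonlinearities, global existence was proved by Nakamura and Ozawa \cite{no} for small data, and by Ibrahim, Majdoub and Masmoudi \cite{imm} for energies up to an explicit threshold. Struwe removed the threshold, first for radial data \cite{struwe-radial} and then in general \cite{struwe-2d}; for scattering see \cite{immn}, \cite{sack}. For faster growth, such as $f(\phi)=\phi e^{\phi^4}$, we know of no published global regularity theorem for general large data, even in the radial class.

In this paper we show that for radial data in two dimensions, no growth condition is needed at all.

\subsection{A one-dimensional analogy}

A rapidly growing $f$ is best thought of as a pair of walls, one at large positive values of $\phi$ and one at large negative values, from which the wave is reflected. Tao \cite{tao} made this picture rigorous for $d=1$ and $f(\phi)=|\phi|^{p-1}\phi$ in the limit $p\to\infty$. His estimates, which are uniform in $p$, rest on two observations. The first is that the energy keeps the two walls apart. Thus $f(\phi)$ locally has only one sign, so each null derivative of $\phi$ is monotone in the other null direction, and is therefore bounded from one side. The second is that near a wall the equation is close to Liouville's equation, which in null coordinates reads
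\begin{equation}\label{liouville}
\psi_{uv}=-e^\psi.
\end{equation}
This equation has the pointwise conservation law $\partial_v(\frac12\psi_u^2-\psi_{uu})=0$, which supplies the bound from the other side.

It is instructive to rewrite the second observation as follows. Let $y(u):=\psi_u(u,0)$ be the incoming wave, and let $m(u,v):=\int_0^v e^{\psi(u,v')}\,dv'$ be the impulse that the wall has delivered to the ray $u$, so that $\psi_u=y-m$. The conservation law then becomes the logistic equation
$$ m_u=m\left(y-\frac m2\right).$$
In particular, for $u\geq u_1$ one has
\begin{equation}\label{logistic}
m(u,v)\leq\max\Big(m(u_1,v),\ 2\sup_{[u_1,u]}y\Big).
\end{equation}
In words, a ray cannot receive a much larger impulse than a ray ahead of it, except through the elastic reflection of the incoming wave. This bound does not depend on the steepness of the wall or on the duration of the contact.

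A general nonlinearity need not resemble an exponential on any scale, and has no such conservation law. Nevertheless, we shall see in Lemma \ref{reflect} that an $L^2$ form of \eqref{logistic} holds for \emph{every} monotone wall. This is the key estimate of the paper.

\subsection{Main results}

From now on $d=2$. We assume that there are constants $A,\Xi\geq1$ such that
\begin{equation}\label{mono}
\begin{aligned}
0\leq f(\xi)&\leq Af(\xi') &&\text{whenever } \Xi\leq\xi\leq\xi',\\
0\geq f(\xi)&\geq Af(\xi') &&\text{whenever } \xi'\leq\xi\leq-\Xi.
\end{aligned}
\end{equation}
This holds with $A=1$ for any defocusing $f$ that is non-decreasing for large $|\xi|$, and in particular for any convex potential $F$ with a minimum. Examples include $\xi e^{\xi^4}$ and arbitrarily long compositions $\sinh\circ\dots\circ\sinh$, as well as staircases with arbitrarily steep steps. We do not assume that $f$ is odd.

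\begin{theorem}[Global regularity]\label{main}
Let $f:\R\to\R$ be smooth and obey \eqref{mono}.
\begin{itemize}
\item[(i)] For any smooth radial $\phi_0,\phi_1:\R^2\to\R$ there is a unique smooth solution $\phi:\R\times\R^2\to\R$ to \eqref{nlw} with initial data $\phi_0,\phi_1$.
\item[(ii)] Suppose that $f(0)=0$ and $s>1$. Then for any radial $(\phi_0,\phi_1)\in H^s\times H^{s-1}(\R^2)$ there is a unique global solution $\phi\in C^0_tH^s_x\cap C^1_tH^{s-1}_x$. On each compact time interval, the solution is a Lipschitz function of the data on bounded sets.
\end{itemize}
\end{theorem}

The underlying estimate (Theorem \ref{apriori} below) depends on $f$ only through the constants in \eqref{mono} and the values of $f$ on one bounded interval. It is quantitative enough to give the following.

\begin{theorem}[Long time behaviour]\label{long}
Let $f$ be smooth and obey \eqref{mono}, and suppose that $F(\xi):=\int_0^\xi f$ is non-negative. Let $\phi_0,\phi_1$ be smooth, radial and compactly supported.
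\begin{itemize}
\item[(i)] There is a constant $C$ such that $\|\phi(t)\|_{L^\infty}\leq C\log^{1/2}(2+|t|)$ for all $t$.
\item[(ii)] If moreover $\xi f(\xi)\geq6F(\xi)$ for all $\xi$, then $\phi$ is bounded, and there are finite energy free waves $\phi_\pm$ such that $\|\nabla_{t,x}(\phi-\phi_\pm)(t)\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{itemize}
\end{theorem}

Part (ii) applies for instance to $f(\xi)=\xi^5w(\xi^2)$, for any smooth non-negative non-decreasing $w$.

\begin{remark}
The range $s>1$ in Theorem \ref{main} cannot be enlarged. A function $\phi_0$ equal to $\log^{1/3}(1/|x|)$ near the origin can lie in $H^1$, but then $\phi_0e^{\phi_0^4}$ is not even locally integrable. Already for Moser--Trudinger growth, the flow in the energy space is ill-behaved at large energies \cite{imm-ill}. By \cite{swz}, the analogue of Theorem \ref{main} is false for $d=4,5$.
\end{remark}

\begin{remark}
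Both the radial symmetry and the hypothesis \eqref{mono} are used in an essential way. We make no claim about non-radial data, or about defocusing nonlinearities that are far from monotone.
\end{remark}

\subsection{An example}\label{example}

For $\eps>0$, the function
$$\phi(u,v)=u-\eps v^2-2\eps\log\left(1+\frac12e^{u/\eps}\int_{-\infty}^ve^{-(v')^2}\,dv'\right)$$
solves the rescaled Liouville equation $\phi_{uv}=-e^{\phi/\eps}$. As $v\to-\infty$ we have $\phi_u\to1$, so the incoming wave is perfectly smooth. As $v\to+\infty$ we have
$$\phi_u\to-\tanh\left(\frac u{2\eps}+\frac12\log\frac{\sqrt\pi}2\right).$$
The rays with $u\gg\eps$ have been reflected, and those with $-u\gg\eps$ have missed the wall. The size of $\phi_u$ has not increased, but $\phi_u$ now changes sign across a layer of width $\eps$. So one should not expect bounds on second derivatives that are uniform in the nonlinearity, whereas bounds on the size of first derivatives have a chance.

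\subsection{Proof strategy}

The standard approach to \eqref{nlw} combines a logarithmic Sobolev inequality such as $\|\phi\|_{L^\infty}^2\leq C\log(2+\|\phi\|_{H^2})$ with an energy estimate for $\nabla\phi$. The latter costs a factor of $f'(\phi)$, which is why this approach is tied to the growth $e^{C\phi^2}$. In view of the above example, we never differentiate the nonlinearity in our \emph{a priori} estimates. Instead we argue by the method of characteristics, in three steps.

First, for a radial wave in two dimensions, the energy flux bounds the variation of $\phi$ along a light ray by the square root of the number of dyadic scales crossed. So a ray approaching the axis needs many scales to travel from one wall to the other. This is the analogue of Tao's first observation.

Second, as long as a bundle of rays sees only one wall, Lemma \ref{reflect} shows that a Morrey norm of the incoming wave grows by at most a constant factor. This norm is subcritical, so that it gains a power of the scale, and the gain outweighs the loss at each change of wall. We conclude that the incoming energy does not concentrate on thin shells.

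Third, this non-concentration makes the free evolution from any scale bounded. Near a positive wall, the positivity of the fundamental solution then stops $\phi$ from rising as we pass to smaller scales. Nor can $\phi$ fall very far, because once it has fallen a little, the monotonicity of $f$ makes the force negligible at all smaller scales.

Several ingredients are borrowed. The overall view of the nonlinearity as a pair of reflecting walls, controlled along characteristics, is that of \cite{tao}. For a hard wall in one dimension, related bounds follow from the explicit description of the solution \cite{bs}, \cite{ff}. The variables $r^{1/2}(\phi_t\pm\phi_r)$ and the use of half-integrals on light cones are familiar from the work of Christodoulou and Tahvildar-Zadeh \cite{ctz} on radial wave maps. Comparison arguments based on the positivity of the fundamental solution go back at least to Keller \cite{keller}.

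Lemma \ref{reflect} is proved in Section \ref{reflect-sec} and the \emph{a priori} estimate in Section \ref{apriori-sec}. The two theorems are deduced in Section \ref{final-sec}.

\section{Notation}

We write $X\ll Y$ for the estimate $X\leq CY$, and $O(Y)$ for a quantity of magnitude at most $CY$. In Section \ref{apriori-sec} the constant $C$ may depend only on $A$ and on an exponent $\gamma$ introduced there. We write $X_+:=\max(X,0)$ and $X_-:=\max(-X,0)$.

For radial functions we set $r:=|x|$ and use the null coordinates
$$u:=\frac{t+r}2,\qquad v:=\frac{t-r}2.$$
Thus $t=u+v$, $r=u-v$, $\partial_u=\partial_t+\partial_r$ and $\partial_v=\partial_t-\partial_r$. As in \cite{tao}, the point with these null coordinates is denoted $\langle u,v\rangle$. The lines of constant $u$ are the \emph{incoming rays}, the lines of constant $v$ are the \emph{outgoing rays}, and $\{u=v\}$ is the \emph{axis}. We work in the diamonds
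$$\diamondsuit_L:=\{\langle u,v\rangle:-L\leq v\leq u\leq L\}=\{|t|+r\leq2L\}.$$

For radial $\phi$, equation \eqref{nlw} becomes
\begin{equation}\label{null}
\phi_{uv}=\frac{\phi_u-\phi_v}{2r}-f(\phi).
\end{equation}
In terms of $a:=r^{1/2}\phi_u$ and $b:=r^{1/2}\phi_v$, this reads
\begin{equation}\label{ab}
a_v=-\frac b{2r}-r^{1/2}f(\phi),\qquad b_u=\frac a{2r}-r^{1/2}f(\phi),
\end{equation}
and the conservation of energy takes the form
\begin{equation}\label{cons}
\partial_v\left(\frac{a^2}2+rF(\phi)\right)+\partial_u\left(\frac{b^2}2+rF(\phi)\right)=0.
\end{equation}
Besides time reversal, we shall use the \emph{sign reversal symmetry}
\begin{equation}\label{sign}
\phi\mapsto-\phi,\qquad f(\xi)\mapsto-f(-\xi),
\end{equation}
which preserves both \eqref{nlw} and \eqref{mono}.

\section{Reflection from a monotone wall}\label{reflect-sec}

Here is the promised substitute for \eqref{logistic}.

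\begin{lemma}[Reflection estimate]\label{reflect}
Let $g:\R\to[0,\infty)$ be a Borel function with $g(\xi)\leq Ag(\xi')$ whenever $\xi\leq\xi'$. Let $\phi$ be $C^1$ on the rectangle
$$R:=\{\langle u,v\rangle:u_1\leq u\leq u_2,\ v_1\leq v\leq v_2\},$$
where $0<u_2-u_1\leq u_1-v_2$. Set $a:=r^{1/2}\phi_u$ and
$$m\langle u,v\rangle:=\int_{v_1}^v\big(r^{1/2}g(\phi)\big)\langle u,v'\rangle\,dv'.$$
Suppose that $|a+m|\leq\alpha(u)$ on $R$ for some $\alpha\in L^2([u_1,u_2])$. Then
$$\big\|\big(m\langle\cdot,v_2\rangle-2A\,m\langle u_1,v_2\rangle\big)_+\big\|_{L^2([u_1,u_2])}\leq3\|\alpha\|_{L^2([u_1,u_2])}.$$
\end{lemma}

\begin{proof}
Let $\rho(v):=u_1-v$ be the radius on the leading ray $u=u_1$. By hypothesis, $\rho\leq r\leq2\rho$ on $R$. We split the impulse according to whether $\phi$ is higher or lower than on the leading ray. Set
$$S:=\{\langle u,v\rangle\in R:\phi\langle u,v\rangle>\phi\langle u_1,v\rangle\},\qquad \tilde m\langle u,v\rangle:=\int_{v_1}^v(1_S\,m_v)\langle u,v'\rangle\,dv'.$$
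Thus $0\leq\tilde m\leq m$. Outside of $S$ we have $g(\phi\langle u,v\rangle)\leq Ag(\phi\langle u_1,v\rangle)$, and hence
$$m\langle u,v_2\rangle\leq2A\,m\langle u_1,v_2\rangle+\tilde m\langle u,v_2\rangle.$$
It therefore suffices to show that $\|\tilde m\langle\cdot,v_2\rangle\|_{L^2}\leq3\|\alpha\|_{L^2}$.

Fix $v$ and write $c:=\phi\langle u_1,v\rangle$. By the change of variables formula,
$$\int_{u_1}^{u_2}1_S\,g(\phi)\phi_u\,du=\int_c^{\max(c,\phi\langle u_2,v\rangle)}g(\xi)\,d\xi\geq0.$$
The point here is that there is no contribution from the leading ray, however much potential energy crosses it. We multiply by $\rho(v)$, integrate in $v$, and use $g(\phi)\phi_u=m_va/r$. Since $1/2\leq\rho/r\leq1$ and $m_v\geq0$, we obtain
\begin{equation}\label{balance}
\iint_Sm_v\,a_-\,du\,dv\leq2\iint_Rm_v\,a_+\,du\,dv.
\end{equation}

Now fix $u$. Since $a\leq\alpha-m$, we have
$$\int_{v_1}^{v_2}m_v\,a_+\,dv\leq\int_{v_1}^{v_2}m_v\,(\alpha-m)_+\,dv\leq\frac12\alpha^2.$$
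The same inequality gives $a_-\geq(\tilde m-\alpha)_+$, and so
$$\int_{v_1}^{v_2}1_S\,m_v\,a_-\,dv\geq\int_{v_1}^{v_2}\tilde m_v\,(\tilde m-\alpha)_+\,dv=\frac12\big(\tilde m\langle u,v_2\rangle-\alpha\big)_+^2.$$
Inserting these two bounds into \eqref{balance} gives
$$\|(\tilde m\langle\cdot,v_2\rangle-\alpha)_+\|_{L^2}\leq\sqrt2\,\|\alpha\|_{L^2},$$
and the claim follows from the triangle inequality.
\end{proof}

\section{A priori estimates}\label{apriori-sec}

The aim of this section is the following estimate. The normalisations $\Xi=1$, (a) and (c) will later be arranged by dividing $\phi$ by a large constant.

\begin{theorem}[A priori bound]\label{apriori}
For any $A\geq1$ and $0<\gamma\leq1/4$ there is a constant $C_0$ with the following property. Let $f$ be smooth and obey \eqref{mono} with $\Xi=1$, and let $F\geq0$ be an antiderivative of $f$. Let $L\geq1$ and $Q\geq2L$, and let $\phi$ be a smooth radial solution to \eqref{nlw} on $\diamondsuit_L$. Assume the following.
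\begin{itemize}
\item[(a)] (Energy) $\int_0^{2L}e(0,r)\,r\,dr\leq1$.
\item[(b)] (Non-concentration) $\int_Ie(0,r)\,r\,dr\leq Q|I|^{2\gamma}$ for all intervals $I\subset[0,2L]$.
\item[(c)] (Short time bound) $|\phi|\leq1$ when $|t|\leq1/Q$.
\item[(d)] (Force at bounded heights) $|f(\xi)|\leq Q$ when $|\xi|\leq C_0$.
\end{itemize}
Set $\lambda_0:=Q^{-8/\gamma}$. Then
\begin{equation}\label{osc-bound}
\underset{0\leq\lambda\leq\lambda_0}{\osc}\ \phi\langle u,u-\lambda\rangle\leq C_0
\end{equation}
for all $0\leq u\leq L$, and
\begin{equation}\label{sup-bound}
|\phi|\leq C_0\log^{1/2}Q\quad\text{on }\diamondsuit_L.
\end{equation}
\end{theorem}

Here $\osc$ denotes the supremum minus the infimum.

During the proof we shall select constants $C_1,\theta,D,K,H$ in this order, each depending only on $A$ and $\gamma$. Finally we take $C_0$ sufficiently large, and in particular larger than $K$ and $H$. The last parameter $H\geq1$ is the height at which we declare the walls to begin. It is important that no implied constant depends on $H$. We set
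$$g(\xi):=f(\xi)1_{\xi>H}.$$
By \eqref{mono}, this function obeys the hypotheses of Lemma \ref{reflect}. By (d),
\begin{equation}\label{remainder}
|f(\xi)-g(\xi)|\leq Q\quad\text{for all }\xi\geq-H.
\end{equation}

We begin with the consequences of energy conservation.

\begin{lemma}[Flux bounds]\label{flux}
We have $\int a^2\,du\leq2$ on every outgoing ray in $\diamondsuit_L$, and $\int b^2\,dv\leq2$ on every incoming ray in $\diamondsuit_L$. If two points of $\diamondsuit_L$ lie on a common ray, at radii $0<r_1\leq r_2$, then the values of $\phi$ at these points differ by at most
\begin{equation}\label{log}
\sqrt{2\log(r_2/r_1)}.
\end{equation}
Finally, if $0<u_0\leq L$ and $0<\nu\leq2u_0$, then
\begin{equation}\label{start}
\int_{u_0-\nu}^{u_0}a\langle u,-u_0\rangle^2\,du\ll Q\nu^{2\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cons}, there is a function $\mathcal E$ on $\diamondsuit_L$ that vanishes on the axis and satisfies
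$$\mathcal E_u=\frac{a^2}2+rF(\phi),\qquad\mathcal E_v=-\frac{b^2}2-rF(\phi).$$
It is non-decreasing in $u$ and non-increasing in $v$, and on the initial surface we have $\mathcal E\langle u,-u\rangle=\int_0^{2u}e(0,r)\,r\,dr$. By (a), it follows that $0\leq\mathcal E\leq1$, which gives the two flux bounds. The bound \eqref{log} then follows from the Cauchy--Schwarz inequality.

The left-hand side of \eqref{start} is at most $2\mathcal E\langle u_0,-u_0\rangle-2\mathcal E\langle u_0-\nu,-u_0\rangle$. Put $u':=(u_0-\nu)_+$. By monotonicity, $\mathcal E\langle u_0-\nu,-u_0\rangle\geq\mathcal E\langle u',-u'\rangle$. The claim now follows from (b) with $I=[2u',2u_0]$.
\end{proof}

In particular, $\phi$ changes by at most $2$ along any piece of a ray on which the radius changes by at most a factor of $2$. We shall use this repeatedly.

\subsection{Non-concentration of the incoming wave}

Fix $0<u_0\leq L$, and write $I_\nu:=[u_0-\nu,u_0]$. For $0<\lambda\leq2u_0$ we define the Morrey norm
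$$Y(\lambda):=\sup_{0<\nu\leq\lambda}\nu^{-\gamma}\,\|a\langle\cdot,u_0-\lambda\rangle\|_{L^2(I_\nu)}.$$
This measures how strongly the incoming energy concentrates near the ray $u=u_0$, at the moment when that ray has radius $\lambda$. By \eqref{start}, $Y(2u_0)\ll Q$.

\begin{lemma}[Passage along one wall]\label{step}
There is a constant $C_1\geq1$, depending only on $A$ and $\gamma$, such that
\begin{equation}\label{step-bound}
Y(\lambda)\leq C_1\big(Y(\Lambda)+\lambda^{-\gamma}+Q^3\big)
\end{equation}
whenever $0<\lambda\leq\Lambda\leq2u_0$ and $H\geq2+2\log^{1/2}(\Lambda/\lambda)$.
\end{lemma}

\begin{proof}
Set $v_1:=u_0-\Lambda$ and $v_2:=u_0-\lambda$, and consider the rectangle in which $u\in I_{\lambda/2}$ and $v_1\leq v\leq v_2$. On this rectangle $\lambda/2\leq r\leq Q$. Any of its points can be joined to $\langle u_0,v_2\rangle$ by an outgoing segment followed by an incoming one, so by \eqref{log} we have $|\phi-\phi\langle u_0,v_2\rangle|\leq H$ there. By the symmetry \eqref{sign} we may take $\phi\langle u_0,v_2\rangle\geq0$. Then $\phi\geq-H$ on the whole rectangle, and only the upper wall is seen.

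Define $m$ as in Lemma \ref{reflect}. Integrating the first equation in \eqref{ab} and using \eqref{remainder}, we find that $|a+m|\leq\alpha(u)$, where
$$\alpha(u):=|a\langle u,v_1\rangle|+\int_{v_1}^{v_2}\left(\frac{|b|}{2r}+Qr^{1/2}\right)dv.$$
By Lemma \ref{flux} and Cauchy--Schwarz, the integral here is $O(\lambda^{-1/2}+Q^{5/2})$. Abbreviating $Z:=Y(\Lambda)+\lambda^{-\gamma}+Q^3$, we thus have
\begin{equation}\label{alpha}
\|\alpha\|_{L^2(I_\nu)}\ll Z\nu^\gamma\quad\text{for all }0<\nu\leq\lambda/2.
\end{equation}
Let $\mu(\nu):=\|m\langle\cdot,v_2\rangle\|_{L^2(I_\nu)}$. Since $m\leq\alpha+|a|$, Lemma \ref{flux} and \eqref{alpha} give
\begin{equation}\label{top}
\mu(\lambda/2)\ll Z\lambda^\gamma+1\ll Z\lambda^\gamma.
\end{equation}

Now let $0<\nu\leq\lambda/2$. By the pigeonhole principle, there is a ray $u_1\in[u_0-\nu,u_0-\nu/2]$ with $m\langle u_1,v_2\rangle\leq(2/\nu)^{1/2}\mu(\nu)$. We apply Lemma \ref{reflect} with this $u_1$ and with $u_2=u_0$; this is permitted because $u_0-u_1\leq\lambda/2\leq u_1-v_2$. For any $0<\kappa\leq1/2$ we have $I_{\kappa\nu}\subset[u_1,u_0]$, and so
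$$\mu(\kappa\nu)\leq3A\kappa^{1/2}\mu(\nu)+3\|\alpha\|_{L^2(I_\nu)}.$$
We choose $\kappa:=(6A)^{-4}$, so that $3A\kappa^{1/2}=\frac12\kappa^{1/4}\leq\frac12\kappa^\gamma$. With \eqref{alpha}, this gives
$$(\kappa\nu)^{-\gamma}\mu(\kappa\nu)\leq\frac12\nu^{-\gamma}\mu(\nu)+O(Z).$$
Iterating this from \eqref{top}, we conclude that $\mu(\nu)\ll Z\nu^\gamma$ for all $0<\nu\leq\lambda/2$.

Since $|a|\leq\alpha+m$, the same bound holds for $\|a\langle\cdot,v_2\rangle\|_{L^2(I_\nu)}$. In the remaining range $\lambda/2\leq\nu\leq\lambda$ it follows directly from Lemma \ref{flux}.
\end{proof}

The loss $C_1$ does not depend on the ratio $\Lambda/\lambda$, so we can spread it over as many scales as we please. Choose $0<\theta<1$ so that $C_1\theta^{\gamma/2}\leq1/2$, and require that
\begin{equation}\label{H1}
H\geq2+2\log^{1/2}(1/\theta).
\end{equation}

\begin{lemma}[Non-concentration]\label{morrey}
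If $0<u_0\leq L$ and $0<\nu\leq\lambda\leq\min(\lambda_0,2u_0)$, then
$$\|a\langle\cdot,u_0-\lambda\rangle\|_{L^2([u_0-\nu,u_0])}\ll(\nu/\lambda)^\gamma.$$
\end{lemma}

\begin{proof}
Write $\tilde Y(\lambda):=\lambda^{\gamma/2}Y(\lambda)$. If $\lambda/\theta\leq2u_0$, then Lemma \ref{step} with $\Lambda=\lambda/\theta$ gives
$$\tilde Y(\lambda)\leq\frac12\tilde Y(\lambda/\theta)+O(\lambda^{-\gamma/2}+Q^4).$$
If instead $\lambda\leq2u_0<\lambda/\theta$, then Lemma \ref{step} with $\Lambda=2u_0$ and the bound $Y(2u_0)\ll Q$ give $\tilde Y(\lambda)\ll\lambda^{-\gamma/2}+Q^4$. Summing a geometric series, we see that this last bound in fact holds for all $0<\lambda\leq2u_0$. For $\lambda\leq\lambda_0$ we have $Q^4\leq\lambda^{-\gamma/2}$, and thus $Y(\lambda)\ll\lambda^{-\gamma}$, as required.
\end{proof}

\subsection{A monotone quantity}

For $\langle u,v\rangle\in\diamondsuit_L$ we define
$$G\langle u,v\rangle:=\phi\langle u,v\rangle+\int_v^u\left(\sqrt{\frac{u-v}{u-u'}}-1\right)\phi_u\langle u',v\rangle\,du'.$$
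This function is continuous and equals $\phi$ on the axis. It is the value that $\phi$ would take at the axis point $\langle u,u\rangle$ if the nonlinearity were switched off after the outgoing ray $v$. The identity below expresses the positivity of the fundamental solution.

\begin{lemma}[Free prediction]\label{predict}
For $v<u$ we have
\begin{equation}\label{Gv}
G_v\langle u,v\rangle=-\int_v^u\frac{u'-v}{\sqrt{(u-u')(u-v)}}\,f(\phi\langle u',v\rangle)\,du'.
\end{equation}
The kernel in \eqref{Gv} is non-negative and has integral $\frac43(u-v)$. Moreover, there is a constant $D=O(1)$ such that
\begin{equation}\label{Gphi}
|G\langle u,v\rangle-\phi\langle u,v\rangle|\leq D\quad\text{whenever }0\leq u-v\leq\min(\lambda_0,2u).
\end{equation}
\end{lemma}

\begin{proof}
Write $r':=u'-v$ and
$$P:=\frac1{\sqrt{(u-u')(u-v)}},\qquad k:=\sqrt{\frac{u-v}{u-u'}}-1,\qquad j:=\sqrt{\frac{u-u'}{u-v}}-1.$$
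Then $k=r'P+j$ and $\partial_vk=\partial_{u'}j=-P/2$. Both $k$ and $j$ vanish at $u'=v$, and $j=-1$ at $u'=u$. Differentiating the definition of $G$, we obtain
$$G_v=\phi_v\langle u,v\rangle+\int_v^u\left(-\frac P2\phi_u+r'P\phi_{uv}+j\phi_{uv}\right)du'.$$
By \eqref{null}, $r'P\phi_{uv}=\frac P2(\phi_u-\phi_v)-r'Pf(\phi)$. An integration by parts gives
$$\int_v^uj\phi_{uv}\,du'=-\phi_v\langle u,v\rangle+\int_v^u\frac P2\phi_v\,du'.$$
All the linear terms cancel, and \eqref{Gv} follows. The integral of $r'P$ is an elementary computation.

For \eqref{Gphi}, note that $0\leq k\leq r'P\leq(r')^{1/2}(u-u')^{-1/2}$. Hence
$$|G-\phi|\langle u,v\rangle\leq\int_v^u\frac{|a\langle u',v\rangle|}{(u-u')^{1/2}}\,du'.$$
We decompose dyadically in $u-u'$, and apply Cauchy--Schwarz and Lemma \ref{morrey} to each piece. The result is $O(\sum_{i\geq0}2^{-\gamma i})=O(1)$.
\end{proof}

\subsection{The oscillation bound}

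Let $\omega(u)$ denote the left-hand side of \eqref{osc-bound}; this is a continuous function of $u\in[0,L]$. Since $4\lambda_0\leq1/Q$, hypothesis (c) gives $\omega(u)\leq2$ for $0\leq u\leq2\lambda_0$. We now set up a continuity argument.

\begin{lemma}[Bootstrap]\label{boot}
There is a constant $K\geq2$, depending only on $A$ and $\gamma$, with the following property. Suppose that $H$ obeys \eqref{H1} and $H\geq2K+4$. If $2\lambda_0\leq u_0\leq L$ and $\omega(u)\leq2K$ for all $0\leq u\leq u_0$, then $\omega(u_0)\leq K$.
\end{lemma}

\begin{proof}
For $0\leq\lambda\leq\lambda_0$, write
$$h(\lambda):=\phi\langle u_0,u_0-\lambda\rangle,\qquad\Gamma_\lambda:=\{\langle u,v\rangle:u_0-\lambda\leq v\leq u\leq u_0\}.$$
We must bound the oscillation of $h$. Note that \eqref{Gphi} holds throughout $\Gamma_{\lambda_0}$.

\emph{Step 1: only one wall is seen.} Let $\langle u,v\rangle\in\Gamma_{\lambda_0}$. By the bootstrap hypothesis, $\phi\langle u,v\rangle$ is within $2K$ of $\phi\langle u,u-\lambda_0\rangle$. Passing through the point $\langle u_0,u-\lambda_0\rangle$ and using \eqref{log} twice, we see that the latter value is within $4$ of $h(\lambda_0)$. Thus $|\phi-h(\lambda_0)|\leq H$ on $\Gamma_{\lambda_0}$. By \eqref{sign} we may take $h(\lambda_0)\geq0$, so that $\phi\geq-H$ on $\Gamma_{\lambda_0}$. This is the only use of the bootstrap hypothesis, and none of the bounds below involve $K$ or $H$.

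By \eqref{remainder}, we may now replace $f$ by $g$ in \eqref{Gv}, at the cost of an error. Along any segment of an incoming ray in $\Gamma_{\lambda_0}$, the integral of this error is at most $\frac23Q\lambda_0^2\leq1$ in magnitude.

\emph{Step 2: the solution cannot rise.} Let $\langle u,v_1\rangle$ and $\langle u,v\rangle$ lie in $\Gamma_{\lambda_0}$, with $v_1\leq v$. Since $g\geq0$, we have $G\langle u,v\rangle\leq G\langle u,v_1\rangle+1$. Hence, by \eqref{Gphi},
$$\phi\langle u,v\rangle\leq\phi\langle u,v_1\rangle+2D+1.$$
Taking $u=u_0$, we obtain
\begin{equation}\label{upper}
h(\lambda)\leq h(\lambda_0)+2D+1\quad\text{for all }0\leq\lambda\leq\lambda_0.
\end{equation}
If instead we take $\langle u,v\rangle\in\Gamma_{\lambda/2}$ and $v_1=u_0-\lambda$, then $\phi\langle u,v_1\rangle\leq h(\lambda)+2$ by \eqref{log}. Therefore
\begin{equation}\label{trap}
\phi\leq h(\lambda)+2D+3\quad\text{on }\Gamma_{\lambda/2},\text{ for all }0<\lambda\leq\lambda_0.
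\end{equation}

\emph{Step 3: the force is weak below the starting height.} Put $\xi_0:=h(\lambda_0)-4$, and consider the rectangle
$$u_0-\lambda_0/4\leq u\leq u_0,\qquad u_0-\lambda_0\leq v\leq u_0-\lambda_0/2,$$
which has area $\lambda_0^2/8$ in the $(u,v)$ plane. On this rectangle $\phi\geq\xi_0$ by \eqref{log}, and so $g(\phi)\geq g(\xi_0)/A$. Also, the kernel in \eqref{Gv} for the ray $u_0$ is at least $1/4$ there. Integrating \eqref{Gv}, we conclude that
$$\frac{\lambda_0^2\,g(\xi_0)}{32A}-1\leq G\langle u_0,u_0-\lambda_0\rangle-G\langle u_0,u_0-\lambda_0/2\rangle.$$
By \eqref{Gphi} and \eqref{log}, the right-hand side is at most $2D+2$. Using the almost monotonicity of $g$ once more, we obtain
\begin{equation}\label{weak}
g(\xi)\ll\lambda_0^{-2}\quad\text{for all }\xi\leq\xi_0.
\end{equation}

\emph{Step 4: the solution cannot fall.} We claim that
\begin{equation}\label{lower}
h(\lambda)\geq h(\lambda_0)-O(1)\quad\text{for all }0\leq\lambda\leq\lambda_0.
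\end{equation}
We may assume that $h$ takes the value $h(\lambda_0)-2D-7$ at some positive $\lambda$, since otherwise the claim is clear by continuity. Let $\lambda_1$ be the largest such $\lambda$. Then \eqref{lower} holds for $\lambda\geq\lambda_1$, and by \eqref{log} it also holds for $\lambda\geq\lambda_1/2$.

By \eqref{trap} we have $\phi\leq\xi_0$ on all of $\Gamma_{\lambda_1/2}$, and so $g(\phi)\ll\lambda_0^{-2}$ there by \eqref{weak}. Integrating \eqref{Gv}, we see that $G$ varies by only $O(1)$ along the part of the ray $u=u_0$ that lies in $\Gamma_{\lambda_1/2}$. By \eqref{Gphi}, this means that $h(\lambda)=h(\lambda_1/2)+O(1)$ for $0\leq\lambda\leq\lambda_1/2$, which proves \eqref{lower}.

From \eqref{upper} and \eqref{lower} we have $\omega(u_0)=O(1)$, with an implied constant that is independent of $K$ and $H$. We take $K$ to be this constant (or $2$, if that is larger).
\end{proof}

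\begin{proof}[Proof of Theorem \ref{apriori}]
F ix $K$ as in Lemma \ref{boot}, and then fix $H\geq2K+4$ obeying \eqref{H1}. By Lemma \ref{boot} and the continuity of $\omega$, we have $\omega\leq K$ on $[0,L]$. This gives \eqref{osc-bound}.

To prove \eqref{sup-bound}, we may assume by time reversal that $t\geq0$, and by (c) that $t\geq1/Q$. We follow the incoming ray through the given point back to the initial surface, where $|\phi|\leq1$. On the part of this ray with $r\leq\lambda_0$, the function $\phi$ changes by at most $K$. On the remaining part it changes by at most $\sqrt{2\log(2L/\lambda_0)}\ll\log^{1/2}Q$, thanks to \eqref{log}.
\end{proof}

\section{Proof of the main theorems}\label{final-sec}

We use the standard local theory for \eqref{nlw} freely; see for instance \cite{sogge}.

\subsection{Smooth data}\label{smooth-sec}

We prove Theorem \ref{main}(i). For $n\geq\Xi$, let $\chi_n:\R\to\R$ be smooth and non-decreasing, equal to the identity on $[-n,n]$, and locally constant outside $[-n-1,n+1]$. Set $f_n:=f\circ\chi_n$. Then $f_n$ obeys \eqref{mono} with the same constants as $f$, and the antiderivative of $f_n$ that agrees with $F$ on $[-n,n]$ is non-negative. As $f_n$ and all its derivatives are bounded, Picard iteration gives a global smooth radial solution $\phi^{(n)}$ with nonlinearity $f_n$ and data $\phi_0,\phi_1$.

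Fix $L\geq1$. By the local theory, there are $t_*>0$ and $M\geq\Xi$ such that $|\phi^{(n)}|\leq M$ on $\diamondsuit_L\cap\{|t|\leq t_*\}$ for all large $n$. Enlarging $M$, we may also assume that $\int_0^{2L}e(0,r)\,r\,dr\leq M^2$. The function $\phi^{(n)}/M$ solves \eqref{nlw} with the nonlinearity $\xi\mapsto f_n(M\xi)/M$, which obeys \eqref{mono} with $\Xi=1$.

For $n\geq C_0M$ large, the hypotheses (a)--(d) of Theorem \ref{apriori} then hold with $\gamma=1/4$ and with some $Q$ independent of $n$. Indeed, (b) holds because the initial energy density is bounded on $\{r\leq2L\}$, and (d) involves only the values of $f$ on $[-C_0M,C_0M]$. We conclude that
$$|\phi^{(n)}|\leq C_0M\log^{1/2}Q\quad\text{on }\diamondsuit_L.$$
Once $n$ exceeds the right-hand side, $\phi^{(n)}$ solves the original equation on $\diamondsuit_L$. By finite speed of propagation, smooth solutions on $\diamondsuit_L$ are unique. So the solutions for different $L$ agree where they overlap, and together they form the required global solution.

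\subsection{Sobolev data}

We prove Theorem \ref{main}(ii). Since $s>1$ and $f(0)=0$, we have the embedding $H^s\subset L^\infty$ and the tame estimate
$$\|f(\phi)\|_{H^s}\leq C(\|\phi\|_{L^\infty})\|\phi\|_{H^s}.$$
Moreover $\phi\mapsto f(\phi)$ is Lipschitz on bounded subsets of $H^s$. Hence \eqref{nlw} is locally well-posed in $H^s\times H^{s-1}$, and a bound on $\|\phi\|_{L^\infty}$ over a time interval $[-T,T]$ implies a bound in $H^s\times H^{s-1}$ and Lipschitz dependence on that interval. By density, it therefore suffices to bound $\|\phi\|_{L^\infty([-T,T]\times\R^2)}$ for smooth compactly supported radial data, in terms of $f$, $s$, $T$ and the $H^s\times H^{s-1}$ norm of the data. All constants in the rest of this subsection may depend on these quantities.

For the region $r\leq1$ we repeat the argument of Section \ref{smooth-sec} with $L=T+1$. The quantities $t_*$ and $M$ are controlled by the local theory. By Sobolev embedding, $\nabla\phi_0$ and $\phi_1$ are bounded in $L^q$ for some $2<q\leq4$, and $\phi_0$ is bounded in $L^\infty$. By H\"older's inequality, hypothesis (b) holds with $\gamma=\frac12-\frac1q$. Theorem \ref{apriori} then gives the required bound.

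For the region $r\geq1$, note that $F_0(\xi):=\int_0^\xi f$ is bounded below and vanishes to second order at the origin. Thus $F_0(\xi)\geq-C\xi^2$. Conservation of the energy with potential $F_0$ and Gronwall's inequality now bound $\|\phi(t)\|_{H^1}$ for $|t|\leq T$. We conclude using the radial Sobolev inequality
\begin{equation}\label{radial}
r\,\phi(t,r)^2\ll\|\phi(t)\|_{L^2}\|\nabla\phi(t)\|_{L^2}.
\end{equation}

\subsection{Long time behaviour}

Finally, we prove Theorem \ref{long}. Implied constants may now depend on $f$ and on the data. The initial energy density is bounded and compactly supported. So in Section \ref{smooth-sec} we may take $t_*$ and $M$ independent of $L$, together with $\gamma=1/4$ and $Q=CL$ for a large constant $C$. Since $\phi(t)$ is supported in $\{r\leq|t|+O(1)\}$, part (i) follows from \eqref{sup-bound}.

For part (ii), it suffices by time reversal to consider large positive $t$. Write $S:=t\partial_t+r\partial_r$ and $B:=t\partial_r+r\partial_t$. The conformal identity (see \cite{strauss}) for radial solutions in two dimensions reads
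\begin{multline*}
\frac d{dt}\int_{\R^2}(S\phi+\phi)^2+(B\phi)^2+2(t^2+r^2)F(\phi)\,dx\\
=2t\int_{\R^2}6F(\phi)-\phi f(\phi)\,dx\leq0.
\end{multline*}
Thus $S\phi+\phi$ and $B\phi$ are bounded in $L^2$. Since $\int_{\R^2}\phi(\phi+r\phi_r)\,dx=0$, we have
$$\frac t2\,\frac d{dt}\|\phi\|_{L^2}^2=\int_{\R^2}\phi\,(S\phi+\phi)\,dx\ll\|\phi\|_{L^2},$$
and so $\|\phi(t)\|_{L^2}\ll\log t$. The identity $(t^2-r^2)\phi_r=tB\phi-rS\phi$ then gives
$$\|\phi_r(t)\|_{L^2(r\leq t/2)}\ll t^{-1}\log t.$$
For $r\geq t/2$, \eqref{radial} and conservation of energy give $\phi^2\ll t^{-1}\log t$. Integrating inwards from $r=t/2$ and using Cauchy--Schwarz, we obtain
\begin{equation}\label{decay}
|\phi(t,r)|\ll\left(\frac{\log t}t\right)^{1/2}\quad\text{whenever }r\geq t^{-40}.
\end{equation}

It remains to treat a tiny neighbourhood of the axis, and this is where Theorem \ref{apriori} is needed. Take $L=t$, so that $\lambda_0=(Ct)^{-32}$. If $r<t^{-40}$, we follow the incoming ray through $(t,r)$ back to radius $\lambda_0$. At that point \eqref{decay} applies, and so \eqref{osc-bound} gives $\phi(t,r)=O(1)$. Thus $\phi$ is bounded.

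The hypothesis $\xi f(\xi)\geq6F(\xi)$ implies that $F(\xi)/\xi^6$ is non-decreasing in $|\xi|$ on each half-line. Hence $F$ vanishes to sixth order at the origin, and $|f(\xi)|\ll|\xi|^5$ on the range of $\phi$. Splitting into the regions $r\geq t^{-40}$ and $r<t^{-40}$, we find that
$$\|f(\phi(t))\|_{L^2}\ll\left(\frac{\log t}t\right)^2\|\phi(t)\|_{L^2}+t^{-40}\ll\frac{\log^3t}{t^2}.$$
This is integrable in time, so the existence of $\phi_+$ follows from Duhamel's formula and the energy inequality. This completes the proof of Theorem \ref{long}.

\end{document}
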